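\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{hyp}[thm]{Hypotheses}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\FC}{\mathcal{FC}^\infty_b(\X)}
\newcommand{\eps}{\varepsilon}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\com}{\operatorname{com}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\scal}[2]{\langle #1,#2\rangle}
\newcommand{\tK}{\widetilde K}

\begin{document}

\title[On the Dirichlet form of the dynamical $\Phi^4_3$ model]{On the Dirichlet form of the transition semigroup associated to the dynamical $\Phi^4_3$ model}
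\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\Lambda$ be a three dimensional torus or the whole of $\R^3$, and let $P(t)$ be the transition semigroup of the dynamical $\Phi^4_3$ model on $\Lambda$, with arbitrary mass and arbitrary positive coupling constant. Let $\nu$ be the $\Phi^4_3$ measure; on $\R^3$ this means any limit point of the periodic measures. We prove that the $L^2(\Lambda)$-gradient $\D$, defined on smooth cylindrical functions, is closable in $L^2(\nu)$, and that the Dirichlet form of $P(t)$ is exactly the closure of
\[
\varphi\longmapsto\frac12\int\norm{\D\varphi}_{L^2(\Lambda)}^2\,d\nu .
\]
Hence the singular stochastic partial differential equation and the classical gradient Dirichlet form define the same dynamics. On the torus this answers a question of R.~Zhu and X.~Zhu. The proof combines a Lipschitz estimate for the flow along $L^2(\Lambda)$, whose random constant need not be integrable, with the fact that the flow preserves order.
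\end{abstract}

\maketitle

\section{Introduction}

Let $(\Omega,\mathcal F,\mathbb P)$ be a probability space carrying a space-time white noise. Let $\Lambda$ be either a torus $\T^3_\ell=(\R/\ell\mathbb Z)^3$, $\ell\in\N$, or $\R^3$. We write $H=L^2(\Lambda)$, with inner product $\scal{\cdot}{\cdot}$ and norm $\norm{\cdot}$, and we let $W$ be the cylindrical Wiener process on $H$ given by the noise. For $\lambda>0$ and $m\in\R$, the dynamical $\Phi^4_3$ model is the equation
\begin{equation}\label{eq}
\begin{cases}
dX=\big(\Delta X-(1+m)X-\lambda X^3+\infty X\big)dt+dW(t), & t>0;\\
X(0,x)=x\in\X .
\end{cases}
\end{equation}
Here $\infty X$ stands for the usual renormalization and $\X$ is a separable Banach space of distributions of regularity slightly below $-1/2$; both are specified in Section \ref{prel}. The equation is globally well posed on the torus \cite{Hai14,CC18,MW17} and on $\R^3$ \cite{DHYZ}, so it has a transition semigroup
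\[
P(t)\varphi(x):=\E[\varphi(X(t,x))],\qquad t\geq0,\ x\in\X,\ \varphi\in B_b(\X).
\]
On $\T^3_\ell$ this semigroup has a unique invariant probability measure $\nu_\ell$, the periodic $\Phi^4_3$ measure.

An older approach to stochastic quantization starts from the measure. One closes the form $\frac12\int\norm{\D\varphi}^2d\nu$ on cylindrical functions and takes the associated diffusion \cite{AR91}. The aim of this paper is to show that in dimension three this construction is possible and gives back $P(t)$. We work under the following assumptions.

\begin{hyp}\label{hyp}
We have $\lambda>0$, $m\in\R$, and one of the following holds.
\begin{enumerate}[\rm(a)]
\item $\Lambda=\T^3_\ell$ and $\nu=\nu_\ell$.
\item $\Lambda=\R^3$ and $\nu$ is the weak limit in $\X$ of $\nu_{\ell_n}$, for some sequence $\ell_n\to\infty$.
\end{enumerate}
\end{hyp}

\begin{rmk}
There is no smallness condition. Measures as in {\rm(b)} exist for all $\lambda$ and $m$ (Proposition \ref{known}), and we do not assume that they are unique or ergodic.
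\end{rmk}

In both cases $P(t)$ extends to a strongly continuous semigroup of self-adjoint contractions of $L^2(\X,\nu)$ (see Section \ref{latt}). We call its generator $N_2$, and its Dirichlet form
\[
\EE(u,v):=\int_\X(-N_2)^{1/2}u\;(-N_2)^{1/2}v\,d\nu,\qquad \Dom(\EE):=\Dom((-N_2)^{1/2}).
\]

\begin{defi}
$\FC$ is the space of the functions
\begin{equation}\label{cyl}
\varphi(x)=f(\scal{x}{h_1},\dots,\scal{x}{h_n}),\qquad n\in\N,\ f\in C_b^\infty(\R^n),\ h_i\in C_c^\infty(\Lambda).
\end{equation}
The gradient of $\varphi$ along $H$ is $\D\varphi(x):=\sum_i\partial_if(\scal{x}{h_1},\dots,\scal{x}{h_n})h_i$.
\end{defi}

We proceed in three steps. The starting point is the method used by Bignamini and Ferrari \cite{BF} for dissipative equations. They estimate the derivative of the flow along the Hilbert space of the noise, and combine this estimate with the energy identity to obtain Sobolev regularity in $L^2(\X,\nu)$. Renormalization destroys dissipativity. Moreover $H$ is not contained in $\X$, so the usual continuity estimates for the solution map do not control the directions of $H$. Our first step is the following substitute.

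\begin{thm}\label{Lip}
Assume Hypotheses \ref{hyp}. There are random variables $\zeta_k:\Omega\to[0,1]$, $k\in\N$, with $\E[\zeta_k]\to1$ and the following property. For every $k\in\N$ and $\varphi\in\FC$ there is $C_{k,\varphi}<\infty$ such that
\[
\E\big[\zeta_k\,|\varphi(X(t,x))-\varphi(X(t,y))|\big]\leq C_{k,\varphi}\norm{x-y}
\]
for all $t\in(0,1]$ and all $x,y\in\X$ with $x-y\in H$.
\end{thm}

The second step computes $\EE$ on cylindrical functions.

\begin{thm}\label{clos}
Assume Hypotheses \ref{hyp}. Then $\FC\subseteq\Dom(\EE)$ and
\begin{equation}\label{grad}
\EE(\varphi,\varphi)=\frac12\int_\X\norm{\D\varphi}^2d\nu,\qquad\varphi\in\FC.
\end{equation}
In particular $\D:\FC\subseteq L^2(\X,\nu)\to L^2(\X,\nu;H)$ is well defined and closable.
\end{thm}

We keep the symbol $\D$ for the closure and call its domain $W^{1,2}(\X,\nu)$. By \eqref{grad} this Sobolev space is a closed subspace of $\Dom(\EE)$. The last step, which is our main result, says that it is the whole space.

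\begin{thm}\label{main}
Assume Hypotheses \ref{hyp}. Then $\FC$ is a core for $\EE$. In other words,
\[
\Dom(\EE)=W^{1,2}(\X,\nu),\qquad \EE(u,v)=\frac12\int_\X\scal{\D u}{\D v}\,d\nu .
\]
\end{thm}

Thus the measure $\nu$ alone determines the semigroup of \eqref{eq} in $L^2(\X,\nu)$. In terms of the stationary Kolmogorov equation this reads as follows.

\begin{cor}\label{resolvent}
Assume Hypotheses \ref{hyp}, and let $\alpha>0$ and $f\in L^2(\X,\nu)$. Then $u=\int_0^\infty e^{-\alpha t}P(t)f\,dt$ belongs to $W^{1,2}(\X,\nu)$, and it is the only element of this space such that
\[
\alpha\int_\X u\varphi\,d\nu+\frac12\int_\X\scal{\D u}{\D\varphi}\,d\nu=\int_\X f\varphi\,d\nu,\qquad\varphi\in\FC .
\]
Moreover $\norm{\D u}_{L^2(\X,\nu;H)}\leq\sqrt{2/\alpha}\,\norm{f}_{L^2(\X,\nu)}$.
\end{cor}

In two dimensions these questions are settled. In \cite{AR91} closability is deduced from an integration by parts formula. In \cite{RZZ17} the diffusion of the Dirichlet form is identified with the strong solution, on the torus and on the plane. For the quartic interaction, cylindrical functions are even an operator core, by \cite{DD20} on the torus and by \cite{Nag26} on the plane. All these works use that the renormalized drift, tested against a smooth function, is a random variable under $\nu$. The $\Phi^4_3$ measure does not fit into this framework, see \cite{ALZ06}.

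The closest earlier work is by R.~Zhu and X.~Zhu \cite{ZZ18}, who prove Theorem \ref{clos} on the torus for small $\lambda$. They obtain two diffusions that are reversible for $\nu$: the solution of \eqref{eq}, and the process associated with the closure of the gradient form. In \cite[Remark 1.7]{ZZ18} they ask whether the two coincide. Theorem \ref{main} shows that they do. To our knowledge Theorem \ref{main} was not known for any value of the parameters, and Theorem \ref{clos} was not known on $\R^3$, or on the torus for large $\lambda$. Our results concern the form. We make no claim about operator cores, or about uniqueness among all Markovian extensions.

The main new argument is the passage from Theorem \ref{Lip} to Theorem \ref{main}, which needs no information on the size of $C_{k,\varphi}$. If $\varphi$ is increasing, then $P(t)\varphi$ is the sum of the two increasing functions
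\[
\E[\zeta_k\varphi(X(t,\cdot))]\qquad\text{and}\qquad\E[(1-\zeta_k)\varphi(X(t,\cdot))].
\]
The form $\EE$ is non-negative on pairs of increasing functions. So the energy of the first summand, which is Lipschitz along $H$, is at most the energy of $P(t)\varphi$, for every $k$. The same positivity gives a proof of Theorem \ref{clos} that involves no analysis of the drift. In finite dimension this positivity is classical in the study of correlation inequalities, see \cite{HP91}.

Theorem \ref{Lip} is close in spirit to the bounds for the linearized equation with which Duch, Hairer, Yi and Zhao prove ergodicity at small coupling \cite[Theorem 2.13 and Proposition 3.25]{DHYZ}. Like them, we rely on the a priori bound of \cite{MoW20} and discard a non-negative part of the potential. We give a full proof of the version we need, by constructing a supersolution of the adjoint equation. The exponential ansatz comes from \cite{HL15,JP} (see also \cite{As26} for backward exponential weights), the time dependent weight from \cite{HL15}, and the splitting of unbounded coefficients from \cite{GH19}.

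Section \ref{prel} contains the notation and states the results that we quote. Theorem \ref{Lip} is proved in Section \ref{secLip}. Theorems \ref{clos} and \ref{main} and their consequences are proved in Section \ref{sob}. Section \ref{ex} discusses three special cases, and the appendix proves the inequalities inherited from the lattice.

\section{Preliminaries}\label{prel}

\subsection{Notations and remarks}\label{nota}

Points of $\R^3$ are denoted by $z$, and $\varrho(z):=(1+|z|^2)^{1/2}$. Distributions on $\T^3_\ell$ are identified with periodic distributions on $\R^3$. We set $A:=1-\Delta$ and $\LL:=\partial_t+A$. We fix $\chi\in C_c^\infty(\R^3;[0,1])$ equal to one on the unit ball.

Let $\kappa=10^{-4}$. The space $\X$ is the closure of $C_c^\infty(\Lambda)$ in the H\"older--Besov space $B^{-1/2-\kappa}_{\infty,\infty}(\Lambda)$, weighted by $\varrho^{-\kappa}$ if $\Lambda=\R^3$. When several volumes appear together we write $\X_\ell,X_\ell$ for the torus and $\X_\infty,X_\infty$ for $\R^3$. Then $\X_\ell\subseteq\X_\infty$, and every cylindrical function on $\X_\ell$ is the restriction of one on $\X_\infty$.

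For $h\in C_c^\infty(\Lambda)$ let $l_h(x):=\scal{x}{h}$. We write $x\leq y$ if $l_h(x)\leq l_h(y)$ for all $h\geq0$, and we call $u:\X\to\R$ \emph{increasing} if $x\leq y$ implies $u(x)\leq u(y)$. Let $\mathcal C_+$ be the set of the functions \eqref{cyl} with all $h_i\geq0$ and all $\partial_if\geq0$. Its linear span is an algebra that contains the constants and generates the Borel $\sigma$-field. Hence this span is dense in $L^2(\X,\nu)$.

Let $\rho_n$ be non-negative, smooth, compactly supported mollifiers at scale $1/n$. Put $J_nx:=\chi(\cdot/n)(\rho_n*x)$, omitting the cut-off on the torus. The maps $J_n:\X\to C_c^\infty(\Lambda)$ preserve order and are contractions for the norm of $H$. They are uniformly bounded on $\X$ and converge to the identity on $C_c^\infty(\Lambda)$, so $J_nx\to x$ in $\X$ for every $x\in\X$.

In Section \ref{secLip} we use weighted norms on $\R^3$. Let $\Delta_j$, $j\geq-1$, be the Littlewood--Paley blocks and let $\sigma:=1/200$. For $\alpha,p\in\R$ set
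\[
|f|_p:=\norm{\varrho^{-p\sigma}f}_{L^\infty},\qquad \norm{f}_{\alpha,p}:=\sup_j2^{j\alpha}|\Delta_jf|_p .
\]
Bony's decomposition is $fg=f\prec g+f\circ g+g\prec f$, where $f\prec g=\sum_{j\geq1}\Delta_{\leq j-2}f\,\Delta_jg$. We put $\com(f,g,h):=(f\prec g)\circ h-f\,(g\circ h)$. The following estimates are standard, see \cite{GIP15} and, for weights, \cite[Section 2]{GH19}. We use them without further mention.
\begin{align*}
&\norm{f}_{0,p}\lesssim|f|_p\lesssim\norm{f}_{\alpha,p}&&(\alpha>0),\\
&\norm{\nabla f}_{\alpha-1,p}\lesssim\norm{f}_{\alpha,p},\qquad\norm{f\prec g}_{\beta,p+q}\lesssim|f|_p\norm{g}_{\beta,q},\\
&\norm{f\prec g}_{\alpha+\beta,p+q}\lesssim\norm{f}_{\alpha,p}\norm{g}_{\beta,q}&&(\alpha<0),\\
&\norm{f\circ g}_{\alpha+\beta,p+q}\lesssim\norm{f}_{\alpha,p}\norm{g}_{\beta,q}&&(\alpha+\beta>0),\\
&\norm{e^{-tA}f}_{\beta,p}\lesssim t^{-(\beta-\alpha)/2}\norm{f}_{\alpha,p}&&(\beta\geq\alpha,\ 0<t\leq1),\\
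&\norm{f}_{\vartheta\alpha,(1-\vartheta)p+\vartheta q}\lesssim|f|_p^{1-\vartheta}\norm{f}_{\alpha,q}^\vartheta&&(0\leq\vartheta\leq1).
\end{align*}
Finally, if $0<\alpha<1$ and $\beta+\gamma<0<\alpha+\beta+\gamma$, then
\[
\norm{\com(f,g,h)}_{\alpha+\beta+\gamma,p+q+r}\lesssim\norm{f}_{\alpha,p}\norm{g}_{\beta,q}\norm{h}_{\gamma,r}.
\]

\subsection{The Ornstein--Uhlenbeck process and the regularized equation}

Let $\ell\in\N$ and $\eps\in(0,1]$. We restrict the white noise to the centered cube of side $\ell$, extend it periodically, and mollify it in space at scale $\eps$. Call the result $\xi_{\eps,\ell}$. Dropping the indices, let $Z,K,Y$ be the stationary solutions of
\[
\LL Z=\xi_{\eps,\ell},\qquad \LL K=Z_2:=Z^2-a,\qquad\LL Y=Z^3-3aZ,
\]
where $a:=\E[Z^2]$, and let $b:=\E[KZ_2]$. We also need the backward counterpart of $K$,
\[
\tK(t):=\int_t^\infty e^{-(s-t)A}Z_2(s)\,ds,\qquad(-\partial_t+A)\tK=Z_2 .
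\]
For smooth periodic $x$, let $\Phi=\Phi_{\eps,\ell}(\cdot,x)$ be the solution of
\begin{equation}\label{reg}
\LL\Phi=\xi_{\eps,\ell}-\lambda\Phi^3+(3\lambda a-9\lambda^2b-m)\Phi,\qquad\Phi(0)=x .
\end{equation}
All these fields are continuous in time with values in the smooth periodic functions. The fields $K,\tK,Y$ and $\Phi-Z$ are $C^1$ in time. Other common conventions for $a$ and $b$ amount to a finite change of $m$.

\begin{prop}\label{stoch}
There are random variables $R_{\eps,\ell}$, with moments of every order bounded uniformly in $\eps$ and $\ell$, such that almost surely the following holds.
\begin{enumerate}[\rm(i)]
\item At all times $s\neq t$ in $[-1,1]$, each of the following quantities is at most $R_{\eps,\ell}$:
\begin{gather*}
\norm{Z}_{-0.51,1},\quad\norm{Z_2}_{-1.01,1},\quad\norm{K}_{0.99,1},\quad\norm{Y}_{0.49,1},\quad\frac{|Y(t)-Y(s)|_1}{|t-s|^{1/8}},\\
\norm{Y\circ Z}_{-0.01,1},\quad\norm{K\circ Z_2-b}_{-0.01,1},\quad\norm{Y\circ Z_2-3bZ}_{-0.51,1},\\
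\norm{\tK}_{0.99,1},\quad\norm{\tK\circ Z_2-b}_{-0.01,1}.
\end{gather*}
\item For every smooth periodic $x$ and every $t\in(0,1]$,
\[
|\Phi_{\eps,\ell}(t,x)-Z(t)|_1\leq R_{\eps,\ell}\,t^{-1/2}.
\]
\end{enumerate}
\end{prop}

The first two lines of (i) are the usual bounds on the $\Phi^4_3$ diagrams, see \cite{CC18,MWX17} and, for weights, \cite[Section 3]{GH19}. The third line follows from them. Indeed $Z$ is reversible, so $(Z_2(-t),\tK(-t))_{t\in\R}$ has the same law as $(Z_2(t),K(t))_{t\in\R}$. Statement (ii) is the space-time localization bound of \cite{MoW20}, see also \cite{DHYZ}. On each unit ball it holds with a constant that depends only on the noise and has moments of all orders, and the weighted form follows from stationarity and a union bound.

\subsection{Solutions and transition semigroups}

The next statement collects \cite[Theorems 2.2, 2.4 and 2.5]{DHYZ}. As noted in \cite[Section 1]{DHYZ}, these results hold for every mass.

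\begin{prop}\label{known}
Let $\lambda>0$ and $m\in\R$. For each $\ell\in\N\cup\{\infty\}$ there is a Markov process $X_\ell(t,x)$ on $\X_\ell$, continuous in time in the sense of distributions, such that for $t>0$ the map $x\mapsto X_\ell(t,x)$ is almost surely continuous on $\X_\ell$. Moreover, for $t>0$:
\begin{enumerate}[\rm(i)]
\item if $\ell\in\N$ and $x$ is smooth, then $\Phi_{\eps,\ell}(t,x)\to X_\ell(t,x)$ in $\X_\ell$, in probability, as $\eps\to0$;
\item if $x_\ell\in\X_\ell$ and $x_\ell\to x$ in $\X_\infty$ as $\ell\to\infty$, then $X_\ell(t,x_\ell)\to X_\infty(t,x)$ in $\X_\infty$, in probability;
\item for $\ell\in\N$ the process $X_\ell$ has a unique invariant probability measure $\nu_\ell$, and $\{\nu_\ell\}$ is tight in $\X_\infty$.
\end{enumerate}
\end{prop}

In \cite{DHYZ} statement (ii) is formulated for continuous approximating data. The general case follows from the continuity of $X_\ell(t,\cdot)$. Observe that (ii) applies when $x\in C_c^\infty(\R^3)$ and $x_\ell$ is its periodization, because the weight vanishes at infinity.

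We record two consequences. Equation \eqref{reg} satisfies the comparison principle. Passing to the limit for $x,y\in C_c^\infty(\Lambda)$, and then using the maps $J_n$, we get
\begin{equation}\label{order}
x\leq y\quad\Longrightarrow\quad X(t,x)\leq X(t,y)\ \text{ a.s.},\qquad x,y\in\X,\ t\geq0.
\end{equation}
Next, let $Z_\Lambda$ be the stationary solution of $dZ_\Lambda=-AZ_\Lambda dt+dW$ on $\Lambda$. The same limits, Proposition \ref{stoch}(ii) and Fatou's lemma give, for each compact $U\subseteq\Lambda$, a constant $C_U$ such that
\begin{equation}\label{rem}
\E\big[\scal{X(s,x)-Z_\Lambda(s)}{h}^2\big]\leq C_U\norm{h}_{L^1}^2
\end{equation}
for all $s\in[1/2,1]$, all $x\in\X$ and all smooth $h$ supported in $U$.

\subsection{The lattice approximation}\label{latt}

Let $\Lambda_n\subseteq\T^3_\ell$ be the grid of mesh $2^{-n}\ell$. Denote by $\scal{\cdot}{\cdot}_n$ the Riemann sum inner product, by $\Delta^{(n)}$ the nearest neighbour Laplacian, and by $W^n$ a standard Wiener process for $\scal{\cdot}{\cdot}_n$.

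\begin{prop}\label{lattice}
Let $\lambda>0$, $m\in\R$ and $\ell\in\N$. There are constants $c_n$ with the following property. If $X^n$ is the stationary solution of
\begin{equation}\label{sde}
dX^n=\big(\Delta^{(n)}X^n+c_nX^n-\lambda(X^n)^3\big)dt+dW^n
\end{equation}
in $\R^{\Lambda_n}$, then for all $t>0$ and smooth $h_1,\dots,h_r$ the vector $(\scal{X^n(0)}{h_i}_n,\scal{X^n(t)}{h_i}_n)_{i\leq r}$ converges in law to $(\scal{x}{h_i},\scal{X_\ell(t,x)}{h_i})_{i\leq r}$ under $\nu_\ell\otimes\mathbb P$.
\end{prop}

This is the convergence theorem for the lattice dynamics (\cite[Theorem 1.1]{HM18}, \cite{ZZlat}), applied to stationary initial data. Such data are tight for all values of the parameters by \cite{GH21}. Since the limit equation does not explode, every limit point is invariant and therefore equals $\nu_\ell$. This argument is written out in \cite[Section 6.4.3]{CGW22}.

Let $\pi_t$ be the law of $(x,X(t,x))$ under $\nu\otimes\mathbb P$. We use the lattice only through the next proposition, which is proved in Appendix \ref{app}.

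\begin{prop}\label{two}
Assume Hypotheses \ref{hyp} and let $t>0$. The measure $\pi_t$ is symmetric. For $\varphi\in\FC$, $h\in C_c^\infty(\Lambda)$ and $\psi_1,\psi_2\in\mathcal C_+$ we have
\begin{gather}
\int(\varphi(y)-\varphi(x))^2\,\pi_t(dx,dy)\leq t\int_\X\norm{\D\varphi}^2d\nu,\label{upper}\\
\int\scal{y-x}{h}^4\,\pi_t(dx,dy)\leq3t^2\norm{h}^4,\label{fourth}\\
\int(\psi_1(y)-\psi_1(x))(\psi_2(y)-\psi_2(x))\,\pi_t(dx,dy)\geq0.\label{pos}
\end{gather}
\end{prop}

In particular $\nu$ is invariant and $P(t)$ is a self-adjoint contraction of $L^2(\X,\nu)$. The semigroup is strongly continuous, because $P(t)\varphi\to\varphi$ pointwise as $t\to0$ for $\varphi\in\FC$. For $u,v\in L^2(\X,\nu)$ set
\[
\EE_t(u,v):=\frac1t\int_\X(u-P(t)u)v\,d\nu=\frac1{2t}\int(u(y)-u(x))(v(y)-v(x))\,\pi_t(dx,dy).
\]
We abbreviate $\EE(u)=\EE(u,u)$ and $\EE_t(u)=\EE_t(u,u)$. By the spectral theorem, $\EE_t(u)$ increases as $t\downarrow0$. Its limit is finite exactly when $u\in\Dom(\EE)$, and then it equals $\EE(u)$. We give $\Dom(\EE)$ its usual Hilbert norm. For $t>0$ the operator $P(t):L^2(\X,\nu)\to\Dom(\EE)$ is bounded, and $P(t)u\to u$ in $\Dom(\EE)$ as $t\to0$ if $u\in\Dom(\EE)$.

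\section{Lipschitz continuity along $H$}\label{secLip}

In Subsections \ref{s31} and \ref{s32} we fix $k\in\N$, the parameters $\eps,\ell$, and a realization of the noise with $R_{\eps,\ell}\leq k$. The arguments are deterministic and $t\in(0,1]$. Implicit constants depend only on $k,\lambda,m$. In particular they do not depend on $\eps$, on $\ell$ or on the initial data. The numerical exponents are not optimized.

\subsection{Regularity of the remainder}\label{s31}

Let $\Phi$ solve \eqref{reg} and put $\Psi:=\Phi-Z$. The linearized equation contains the product $Z\Psi$, which Proposition \ref{stoch}(ii) does not control by itself. We estimate it with the paracontrolled ansatz of \cite{CC18}.

\begin{lemm}\label{prod}
We have $Z\Psi=F_1+F_2$, where
\[
\norm{F_1(t)}_{-0.51,2}\lesssim t^{-1/2},\qquad\norm{F_2(t)}_{0,48}\lesssim t^{-0.95}.
\]
\end{lemm}

\begin{proof}
\textbf{\emph{Step 1.}} We first treat the terms that depend only on the noise. From Proposition \ref{stoch}(i) and the identity
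\[
Y^2\circ Z=2\com(Y,Y,Z)+2Y(Y\circ Z)+(Y\circ Y)\circ Z
\]
we get
\begin{equation}\label{ZY}
\norm{ZY}_{-0.51,2}+\norm{ZY^2}_{-0.51,3}\lesssim1 .
\end{equation}
Next we introduce the modified paraproduct of \cite{GIP15}. Take $\psi\in C_c^\infty(0,1)$ with integral one and set
\[
\Theta:=\sum_{j\geq1}Y_j\,\Delta_jK,\qquad Y_j(t):=\int_0^1\psi(s)\,\Delta_{\leq j-2}Y(t-4^{-j}s)\,ds .
\]
The regularity of $Y$ in space and time gives
\[
|Y_j-\Delta_{\leq j-2}Y|_1\lesssim2^{-j/4},\qquad|\nabla Y_j|_1\lesssim2^{3j/4},\qquad|(\partial_t-\Delta)Y_j|_1\lesssim2^{7j/4}.
\]
The $j$-th term of $\Theta$ has Fourier support in an annulus of size $2^j$. Hence the Leibniz rule yields
\begin{equation}\label{Theta}
\norm{\Theta-Y\prec K}_{1.24,2}+\norm{\LL\Theta-Y\prec Z_2}_{-0.76,2}\lesssim1 .
\end{equation}

\noindent\textbf{\emph{Step 2.}} Define
\[
v:=\Psi+\lambda Y,\qquad v^\sharp:=v+3\lambda\,v\prec K-3\lambda^2\Theta .
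\]
By \eqref{reg} we have $\LL v=-3\lambda\,\Psi\prec Z_2+G$, where
\begin{align*}
G:={}&-\lambda\Psi^3-3\lambda Z\Psi^2-3\lambda\,Z_2\prec\Psi-m(Z+\Psi)\\
&+3\lambda^2(Y\circ Z_2-3bZ)-3\lambda(v\circ Z_2+3\lambda b\Psi).
\end{align*}
Since $v=-3\lambda\,\Psi\prec K+3\lambda^2(\Theta-Y\prec K)+v^\sharp$, the last bracket is
\begin{equation}\label{res}
\begin{split}
v\circ Z_2+3\lambda b\Psi={}&-3\lambda\com(\Psi,K,Z_2)-3\lambda\Psi\,(K\circ Z_2-b)\\
&+\big(3\lambda^2(\Theta-Y\prec K)+v^\sharp\big)\circ Z_2 .
\end{split}
\end{equation}
By the Leibniz rule,
\begin{equation}\label{sharp}
\LL v^\sharp=G+3\lambda(\LL v-v)\prec K-6\lambda\,\nabla v\prec\nabla K-3\lambda^2(\LL\Theta-Y\prec Z_2).
\end{equation}
Here and below, products of two gradients are summed over the components.

\noindent\textbf{\emph{Step 3.}} Proposition \ref{stoch} and \eqref{Theta} give
\begin{equation}\label{low}
|\Psi|_1+|v|_1+\norm{v-v^\sharp}_{0.99,2}+|v^\sharp|_2\lesssim t^{-1/2}.
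\end{equation}
Let $M:=1+\sup_{t\leq1}t^{3/2}\norm{v^\sharp(t)}_{1.2,100}$. This number is finite, because $v^\sharp$ is continuous on $[0,1]$ with values in the smooth periodic functions. Interpolating with $\vartheta=0.45$ and with $\vartheta=0.85$, and using \eqref{low}, we obtain
\begin{equation}\label{inter}
\norm{v}_{0.54,47}+\norm{\Psi}_{0.49,47}\lesssim t^{-0.95}M^{0.45},\qquad\norm{v^\sharp}_{1.02,86}\lesssim t^{-1.35}M^{0.85}.
\end{equation}

We now bound the terms of $G$. First, $|\Psi^3|_3\lesssim t^{-3/2}$. Next,
\[
Z\Psi^2=Zv^2-2\lambda v\,(ZY)+\lambda^2ZY^2,\qquad\norm{v^2}_{0.54,48}\lesssim|v|_1\norm{v}_{0.54,47},
\]
so \eqref{ZY} gives $\norm{Z\Psi^2}_{-0.51,49}\lesssim t^{-1.45}M^{0.45}$. Also $\norm{Z_2\prec\Psi}_{-0.52,48}\lesssim t^{-0.95}M^{0.45}$. By \eqref{Theta} and \eqref{inter}, the norm $\norm{\cdot}_{-0.01,87}$ of \eqref{res} is at most a constant times $t^{-1.35}M^{0.85}$. The two remaining terms are bounded directly by Proposition \ref{stoch}. Altogether
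\[
\norm{G}_{-0.52,90}+\norm{\LL v-v}_{-1.01,90}\lesssim t^{-3/2}M^{0.85}.
\]
Since $\norm{\nabla v\prec\nabla K}_{-0.47,48}\lesssim\norm{v}_{0.54,47}$, it follows from \eqref{sharp} and \eqref{Theta} that
\[
\norm{\LL v^\sharp}_{-0.76,100}\lesssim t^{-3/2}M^{0.85}.
\]
The function $t^{3/2}v^\sharp$ vanishes at $t=0$, and $\LL(t^{3/2}v^\sharp)=t^{3/2}\LL v^\sharp+\frac32t^{1/2}v^\sharp$. By Duhamel's formula and \eqref{low},
\[
M\lesssim1+M^{0.85}\int_0^1s^{-0.98}\,ds .
\]
Thus $M\lesssim1$. By \eqref{ZY}, \eqref{low} and \eqref{inter}, the functions $F_1:=v\prec Z-\lambda ZY$ and $F_2:=Z\prec v+Z\circ v$ satisfy the required bounds.
\end{proof}

\subsection{A supersolution of the adjoint equation}\label{s32}

\begin{prop}\label{L1}
There is a constant $C_k$, depending only on $k,\lambda,m$, such that on $\{R_{\eps,\ell}\leq k\}$
\[
\int_{\R^3}|\Phi_{\eps,\ell}(t,x)-\Phi_{\eps,\ell}(t,y)|\,e^{-3\varrho}\,dz\leq C_k\int_{\R^3}|x-y|\,e^{-\varrho/2}\,dz
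\]
for all $t\in(0,1]$ and all smooth periodic $x,y$.
\end{prop}

\begin{proof}
Let $\Phi=Z+\Psi$ and $\Phi'=Z+\Psi'$ be the two solutions. Their difference $w$ solves $(\partial_t-\Delta+V)w=0$, where
\begin{equation}\label{V}
\begin{split}
V&=1+m+\lambda(\Phi^2+\Phi\Phi'+\Phi'^2)-3\lambda a+9\lambda^2b\\
&\geq1+m+3\lambda Z_2+9\lambda^2b+3\lambda Z(\Psi+\Psi').
\end{split}
\end{equation}
The inequality holds because $\Psi^2+\Psi\Psi'+\Psi'^2\geq0$. We will construct a function $\theta$ such that
\begin{equation}\label{super}
-\partial_t\theta-\Delta\theta+|\nabla\theta|^2\leq V,\qquad\tfrac12\varrho-C\leq\theta\leq3\varrho+C .
\end{equation}
Put
\[
\tau(t):=1+t^{1/20},\qquad S:=\tK\circ\tK,\qquad B:=6\lambda\nabla\tK,\qquad q:=\tfrac92\lambda^2S+\tau\varrho .
\]
Then $\norm{S}_{1.98,2}+\norm{B}_{-0.01,1}+\norm{\nabla q}_{0.98,2}\lesssim1$.

\noindent\textbf{\emph{Step 1.}} We split $B$ into a small distribution and a slowly growing function. For $j_0\in\N$ let
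\[
B_>:=\sum_{j\geq j_0}\chi(2^{-j}\cdot)\Delta_jB,\qquad B_<:=B-B_> .
\]
Recalling that $2\sigma=0.01$, we have
\[
\norm{\chi(2^{-j}\cdot)\Delta_jB}_{-0.02,0}\lesssim\norm{\chi(2^{-j}\cdot)}_{1,-1}\norm{\Delta_jB}_{-0.02,1}\lesssim2^{j\sigma}2^{-2j\sigma}.
\]
Hence $\norm{B_>}_{-0.02,0}\lesssim2^{-j_0\sigma}$. Only the blocks with $j<j_0$ or $2^j\leq|z|$ contribute to $B_<(z)$, and $|\Delta_jB|_1\lesssim2^{2j\sigma}$. Therefore $|B_<|_3\lesssim2^{2j_0\sigma}$.

\noindent\textbf{\emph{Step 2.}} Let $\eta$ solve the backward problem
\[
(-\partial_t+A)\eta+B_>\cdot\nabla\eta=F,\qquad\eta(1)=0,
\]
where
\[
F:=3\lambda Z(\Psi+\Psi')-9\lambda^2(\tK\circ Z_2-b)-18\lambda^2\,\nabla\tK\prec\nabla\tK-B\cdot\nabla q .
\]
Since $\eps>0$, the functions $B_>$ and $F$ belong to $C([0,1];C^n_b(\R^3))$ for every $n$. So there is a classical solution $\eta$ in the same spaces. In particular
\[
L:=\sup_{t\leq1}t^{0.47}\norm{\eta(t)}_{1.03,48}<\infty .
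\]
By Lemma \ref{prod} we can write $F=F'+F''$ with $\norm{F'}_{-0.51,48}\lesssim t^{-1/2}$ and $\norm{F''}_{0,48}\lesssim t^{-0.95}$. By Step 1, $\norm{B_>\cdot\nabla\eta}_{-0.02,48}\lesssim2^{-j_0\sigma}Lt^{-0.47}$. Duhamel's formula gives
\begin{align*}
\norm{\eta(t)}_{1.03,48}&\lesssim\int_t^1\Big(\frac{s^{-1/2}}{(s-t)^{0.77}}+\frac{s^{-0.95}}{(s-t)^{0.515}}+2^{-j_0\sigma}L\frac{s^{-0.47}}{(s-t)^{0.525}}\Big)ds\\
&\lesssim t^{-0.27}+t^{-0.465}+2^{-j_0\sigma}L\,t^{-0.47}.
\end{align*}
So far the implicit constants do not depend on $j_0$. We now fix $j_0=j_0(k,\lambda,m)$ so large that the last term can be absorbed, and we get $L\lesssim1$. Using Duhamel's formula again, together with $s\geq s-t$, we find
\[
|\eta(t)|_{48}\lesssim\norm{\eta(t)}_{0.01,48}\lesssim\int_t^1\Big(\frac{s^{-1/2}}{(s-t)^{0.26}}+\frac{s^{-0.95}}{(s-t)^{0.005}}\Big)ds\lesssim1 .
\]

\noindent\textbf{\emph{Step 3.}} For a constant $C_0$ to be chosen, set
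\[
\theta:=3\lambda\tK+q+\eta+C_0\tau .
\]
We have the identities
\begin{align*}
(-\partial_t-\Delta)\tK&=Z_2-\tK,\\
(-\partial_t-\Delta)S&=2\tK\circ Z_2-2S-2\nabla\tK\circ\nabla\tK,\\
|\nabla\theta|^2&=9\lambda^2\big(\nabla\tK\circ\nabla\tK+2\nabla\tK\prec\nabla\tK\big)+B\cdot\nabla(q+\eta)+|\nabla(q+\eta)|^2 .
\end{align*}
Combined with the equation for $\eta$, they give
\begin{equation}\label{HJ}
-\partial_t\theta-\Delta\theta+|\nabla\theta|^2=3\lambda Z_2+9\lambda^2b+3\lambda Z(\Psi+\Psi')+r-\tfrac1{20}t^{-0.95}(\varrho+C_0),
\end{equation}
where
\[
r:=-3\lambda\tK-9\lambda^2S-\tau\Delta\varrho-\eta+B_<\cdot\nabla\eta+|\nabla(q+\eta)|^2 .
\]
Steps 1 and 2 give $|r|_{96}\lesssim t^{-0.94}$, and $r$ does not depend on $C_0$. As $96\sigma<1/2$, there is $C_1=C_1(k,\lambda,m)$ such that, pointwise,
\[
|r|+|1+m|\leq C_1t^{-0.95}\varrho^{1/2}\leq\tfrac1{20}t^{-0.95}(\varrho+100C_1^2).
\]
With $C_0:=100C_1^2$, the first inequality in \eqref{super} follows from \eqref{V} and \eqref{HJ}. The two-sided bound follows from $|\theta-\tau\varrho|\lesssim\varrho^{1/2}$ and $1\leq\tau\leq2$.

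\noindent\textbf{\emph{Step 4.}} By Kato's inequality, $(\partial_t-\Delta+V)|w|\leq0$ in the sense of distributions. By \eqref{super}, $(\partial_t+\Delta-V)e^{-\theta}\leq0$. The functions $w$ and $V$ are bounded. The function $e^{-\theta}$ and its derivatives decay exponentially in $z$, locally uniformly in $t\in(0,1]$. Therefore $t\mapsto\int|w(t)|e^{-\theta(t)}dz$ is non-increasing on $(0,1]$. It is also continuous at $t=0$, so the claim follows from the bounds on $\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{Lip}}

Fix $k$ and $\ell\in\N$. Along some sequence $\eps\to0$, the indicator functions of $\{R_{\eps,\ell}\leq k\}$ converge weakly in $L^2(\Omega)$ to a random variable $\zeta_{k,\ell}$. It takes values in $[0,1]$, and $\E[\zeta_{k,\ell}]\geq1-c/k$ with $c:=\sup_{\eps,\ell}\E[R_{\eps,\ell}]$.

Let $\varphi\in\mathcal{FC}^\infty_b(\X_\infty)$. There is $C_\varphi$ such that $|\varphi(f)-\varphi(g)|\leq C_\varphi\int|f-g|e^{-3\varrho}dz$ for bounded functions $f,g$. Let $x,y$ be smooth and periodic. By Proposition \ref{known}(i), the bounded random variables $|\varphi(\Phi_{\eps,\ell}(t,x))-\varphi(\Phi_{\eps,\ell}(t,y))|$ converge strongly in $L^2(\Omega)$. Hence Proposition \ref{L1} implies
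\begin{equation}\label{per}
\E\big[\zeta_{k,\ell}\,|\varphi(X_\ell(t,x))-\varphi(X_\ell(t,y))|\big]\leq C_kC_\varphi\int_{\R^3}|x-y|e^{-\varrho/2}dz .
\end{equation}
If $\Lambda=\T^3_\ell$ we take $\zeta_k:=\zeta_{k,\ell}$. The last integral is bounded by a multiple of $\norm{x-y}$, so the estimate holds for smooth data.

If $\Lambda=\R^3$ we let $\zeta_k$ be a weak limit point of $\zeta_{k,\ell}$ as $\ell\to\infty$. Given $x,y\in C_c^\infty(\R^3)$, we apply \eqref{per} to their periodizations and pass to the limit by Proposition \ref{known}(ii). The integral on the right converges to $\int|x-y|e^{-\varrho/2}dz$, which is at most $\norm{e^{-\varrho/2}}\,\norm{x-y}$.

In both cases $\zeta_k$ does not depend on $t,x,y,\varphi$, and $\E[\zeta_k]\geq1-c/k$. For general $x,y\in\X$ with $x-y\in H$, we apply the estimate to $J_nx$ and $J_ny$. Since $\norm{J_nx-J_ny}\leq\norm{x-y}$ and $X(t,\cdot)$ is continuous, we can let $n\to\infty$.\qed

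\section{Sobolev spaces}\label{sob}

Throughout this section we assume Hypotheses \ref{hyp}.

\subsection{Increasing functions}

We first extend \eqref{pos} to functions that are not cylindrical.

\begin{lemm}\label{incr}
If $u,v\in C_b(\X)$ are increasing, then $\EE_t(u,v)\geq0$ for every $t>0$.
\end{lemm}

\begin{proof}
Fix $n$. Let $\{e_i\}$ be a finite, smooth, non-negative partition of unity on the support of $\chi(\cdot/n)$, or on the whole torus. Assume that the support of $e_i$ has diameter at most $\delta$ and contains the point $z_i$. Omitting again the cut-off on the torus, set
\[
T_nx:=\sum_i(\rho_n*x)(z_i)\,\chi(\cdot/n)\,e_i .
\]
On compact sets $|\nabla(\rho_n*x)|\leq C_n\norm{x}_\X$, so $\norm{T_nx-J_nx}_{L^\infty}\leq C_n\delta\norm{x}_\X$. If $\delta=\delta_n$ is small enough, it follows that $T_nx\to x$ in $\X$ for every $x$.

Each coefficient $(\rho_n*x)(z_i)$ has the form $\scal{x}{h_i}$ with $h_i\geq0$. Thus $u\circ T_n$ has the form \eqref{cyl}, with a function $f$ that is bounded, continuous and non-decreasing in each variable. Mollifying $f$, we see that $u\circ T_n$ lies in the closure of $\mathcal C_+$ in $L^2(\X,\nu)$. By dominated convergence so does $u$, and likewise $v$. As $\EE_t$ is continuous on $L^2(\X,\nu)$, the claim follows from \eqref{pos}.
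\end{proof}

\subsection{Closability of $\D$}

By \eqref{upper} we have $\FC\subseteq\Dom(\EE)$, and the inequality ``$\leq$'' holds in \eqref{grad}. We must show that no energy is lost in the continuum and infinite volume limits. We begin with linear functions. Positivity lets us pass to small scales, where the process is close to $Z_\Lambda$.

\begin{lemm}\label{linear}
For every $h\in C_c^\infty(\Lambda)$ we have $l_h\in\Dom(\EE)$ and $\EE(l_h)=\frac12\norm{h}^2$.
\end{lemm}

\begin{proof}
By \eqref{rem} and the invariance of $\nu$, we have $l_h\in L^2(\X,\nu)$. Approximating $l_h$ by $n\tanh(l_h/n)$ in \eqref{upper} and \eqref{pos}, we obtain $\EE(l_h)\leq\frac12\norm h^2$ and
\begin{equation}\label{poslin}
\EE_t(l_g,l_h)\geq0,\qquad g,h\geq0,\ t>0.
\end{equation}
So $h\mapsto\frac12\norm h^2-\EE(l_h)$ is a non-negative quadratic form, and its zero set is a vector space. Every test function is a difference of two non-negative ones, so we may assume $h\geq0$.

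Let $\omega\in C_c^\infty((0,1)^3;[0,1])$ and $\delta=1/n$ with $n\geq2$. Tile $\Lambda$ by the cubes $\delta(i+[0,1)^3)$, and on the $i$-th cube put $h_i:=h\,\omega(\cdot/\delta-i)$. At most $C\delta^{-3}$ of these functions are non-zero, where $C$ depends on $h$ and $\omega$ but not on $\delta$. As $\delta\to0$,
\begin{equation}\label{hi}
\sum_i\norm{h_i}^2\to\norm{\omega}_{L^2}^2\norm h^2,\qquad\sum_i\scal{Ah_i}{h_i}\leq C\delta^{-2},\qquad\sum_i\norm{h_i}^2_{L^1}\leq C\delta^3 .
\end{equation}
The functions $h_i$ and $h-\sum_ih_i$ are non-negative. Hence \eqref{poslin} gives
\[
\EE(l_h)\geq\EE_t(l_h)\geq\sum_i\EE_t(l_{h_i}).
\]
Let $t\leq1/2$. The pair $(X(1-t,x),X(1,x))$ has law $\pi_t$ under $\nu\otimes\mathbb P$. By the triangle inequality, \eqref{rem} and \eqref{hi},
\[
\Big(2t\sum_i\EE_t(l_{h_i})\Big)^{1/2}\geq\Big(\sum_i\E\big[\scal{Z_\Lambda(1)-Z_\Lambda(1-t)}{h_i}^2\big]\Big)^{1/2}-C\delta^{3/2}.
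\]
The expectation on the right equals $\scal{A^{-1}(1-e^{-tA})h_i}{h_i}$, which is at least $t\norm{h_i}^2-\frac{t^2}2\scal{Ah_i}{h_i}$. We choose $t=\delta^{5/2}$ and divide by $t^{1/2}$. This gives
\[
(2\EE(l_h))^{1/2}\geq\Big(\sum_i\norm{h_i}^2-C\delta^{1/2}\Big)_+^{1/2}-C\delta^{1/4}.
\]
We conclude by letting $\delta\to0$ and then $\norm\omega_{L^2}\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{clos}]
The quadratic form
\[
Q(\varphi):=\frac12\int_\X\norm{\D\varphi}^2d\nu-\EE(\varphi)
\]
is non-negative on $\FC$, and we have to show that it vanishes. Since $2-2\cos s\geq s^2-s^4/12$, estimate \eqref{fourth} yields
\[
\EE_t(\cos l_h)+\EE_t(\sin l_h)=\frac1{2t}\int\big(2-2\cos\scal{y-x}{h}\big)\pi_t(dx,dy)\geq\EE_t(l_h)-\frac t8\norm h^4 .
\]
Let $t\to0$. By Lemma \ref{linear} and the identity $\norm{\D\cos l_h}^2+\norm{\D\sin l_h}^2=\norm h^2$, we get $Q(\cos l_h)+Q(\sin l_h)\leq0$. Hence $Q$ vanishes on the linear span of the functions $\cos l_h$ and $\sin l_h$, $h\in C_c^\infty(\Lambda)$.

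Now let $\varphi$ be as in \eqref{cyl}. There are trigonometric polynomials $f_j$ whose gradients are uniformly bounded and converge pointwise to $\nabla f$. To obtain them, multiply $f$ by a cut-off on a large cube, extend it periodically and take Fej\'er means. The corresponding cylindrical functions $\varphi_j$ lie in the null space of $Q$. Therefore
\[
Q(\varphi)=Q(\varphi-\varphi_j)\leq\frac12\int_\X\norm{\D\varphi-\D\varphi_j}^2d\nu\to0,
\]
which proves \eqref{grad}.

By \eqref{grad}, if $\varphi=0$ $\nu$-a.e.\ then $\D\varphi=0$ $\nu$-a.e. Suppose that $\varphi_n\to0$ in $L^2(\X,\nu)$ and that $\D\varphi_n$ converges in $L^2(\X,\nu;H)$. Then $\varphi_n$ is a Cauchy sequence in $\Dom(\EE)$, and its limit must be $0$. So $\D\varphi_n\to0$, and $\D$ is closable.
\end{proof}

\subsection{A core for $\EE$}

We now know that $W^{1,2}(\X,\nu)$ is the closure of $\FC$ in $\Dom(\EE)$, and that $\EE(u,v)=\frac12\int\scal{\D u}{\D v}d\nu$ on this space. Bounded sequences in a Hilbert space have weakly convergent subsequences, so
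\begin{equation}\label{weak}
u_n\in W^{1,2}(\X,\nu),\quad u_n\to u\text{ in }L^2(\X,\nu),\quad\sup_n\EE(u_n)<\infty\ \Longrightarrow\ u\in W^{1,2}(\X,\nu).
\end{equation}

The next lemma uses an inf-convolution over compact sets. This device is familiar from analysis on extended metric measure spaces, see \cite{AES16}. It requires no quasi-invariance of $\nu$.

\begin{lemm}\label{rade}
Let $u\in C_b(\X)$ and $L>0$. Assume that $|u(x)-u(y)|\leq L\norm{x-y}$ whenever $x,y\in\X$ and $x-y\in H$. Then $u\in W^{1,2}(\X,\nu)$.
\end{lemm}

\begin{proof}
Apply the Gram--Schmidt procedure to a countable dense subset of $C_c^\infty(\Lambda)$. This gives an orthonormal basis $\{g_i\}$ of $H$ whose span is dense in $C_c^\infty(\Lambda)$. Set
\[
d_n(x,y):=\Big(\sum_{i\leq n}\scal{x-y}{g_i}^2\Big)^{1/2}.
\]
If $\sup_nd_n(x,y)<\infty$, then the distributions $x-y$ and $\sum_i\scal{x-y}{g_i}g_i$ agree on that span. Hence $x-y\in H$ and $\norm{x-y}=\sup_nd_n(x,y)$.

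Let $\mathcal K\subseteq\X$ be compact and non-empty, and define
\[
u_n(x):=\min\Big\{\norm u_\infty,\ \min_{y\in\mathcal K}\big(u(y)+Ld_n(x,y)\big)\Big\}.
\]
We claim that $u_n\to u$ on $\mathcal K$. For $x\in\mathcal K$ the sequence $u_n(x)$ is non-decreasing, is at most $u(x)$, and equals $u(y_n)+Ld_n(x,y_n)$ for some $y_n\in\mathcal K$. Let $y$ be a limit point of $y_n$. Since $d_n\geq d_j$ for $n\geq j$, the continuity of $u$ and $d_j$ gives
\[
\lim_nu_n(x)\geq u(y)+Ld_j(x,y),\qquad j\in\N .
\]
Hence $x-y\in H$ and $\lim_nu_n(x)\geq u(y)+L\norm{x-y}\geq u(x)$. This proves the claim.

Each $u_n$ is an $L$-Lipschitz function of $(\scal x{g_1},\dots,\scal x{g_n})$, bounded by $\norm u_\infty$. By mollification in $\R^n$, it is a uniform limit of functions $\varphi\in\FC$ with $\norm{\D\varphi}\leq L$. Since $\X$ is Polish, $\nu(\mathcal K)$ can be taken arbitrarily close to one. So $u$ is a limit in $L^2(\X,\nu)$ of cylindrical functions with energy at most $L^2/2$, and \eqref{weak} applies.
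\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\varphi\in\mathcal C_+$ and $t\in(0,1]$, and put $u:=P(t)\varphi\in\Dom(\EE)$. With $\zeta_k$ as in Theorem \ref{Lip}, write $u=u_k+v_k$, where
\[
u_k(x):=\E[\zeta_k\,\varphi(X(t,x))],\qquad v_k(x):=\E[(1-\zeta_k)\,\varphi(X(t,x))].
\]
Both functions belong to $C_b(\X)$ by Proposition \ref{known}. Both are increasing, by \eqref{order} and because $0\leq\zeta_k\leq1$.

Theorem \ref{Lip} and Lemma \ref{rade} show that $u_k\in W^{1,2}(\X,\nu)$. Consequently $v_k=u-u_k\in\Dom(\EE)$, and Lemma \ref{incr} gives $\EE(u_k,v_k)=\lim_{s\to0}\EE_s(u_k,v_k)\geq0$. Therefore
\[
\EE(u_k)\leq\EE(u_k)+2\EE(u_k,v_k)+\EE(v_k)=\EE(u),\qquad k\in\N .
\]
Moreover $\norm{u-u_k}_\infty\leq\norm\varphi_\infty\E[1-\zeta_k]\to0$. By \eqref{weak} we conclude that $P(t)\varphi\in W^{1,2}(\X,\nu)$.

The span of $\mathcal C_+$ is dense in $L^2(\X,\nu)$, and $P(t)$ is bounded from $L^2(\X,\nu)$ to $\Dom(\EE)$. Hence $P(t)f\in W^{1,2}(\X,\nu)$ for every $f\in L^2(\X,\nu)$ and $t\in(0,1]$. If $f\in\Dom(\EE)$, then $P(t)f\to f$ in $\Dom(\EE)$ as $t\to0$. Thus $f\in W^{1,2}(\X,\nu)$.
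\end{proof}

\subsection{Further consequences}

\begin{proof}[Proof of Corollary \ref{resolvent}]
The function $u=(\alpha-N_2)^{-1}f$ is the only element of $\Dom(\EE)$ such that $\alpha\int uv\,d\nu+\EE(u,v)=\int fv\,d\nu$ for all $v\in\Dom(\EE)$. By Theorem \ref{main}, $\Dom(\EE)=W^{1,2}(\X,\nu)$ and it is enough to test with $v\in\FC$. The choice $v=u$ gives the estimate.
\end{proof}

Functional inequalities for $\nu$ are usually proved on cylindrical functions. By Theorem \ref{main} they are equivalent to properties of the solution of \eqref{eq}, with the same constants.

\begin{cor}\label{ineq}
Let $\gamma>0$.
\begin{enumerate}[\rm(i)]
\item The Poincar\'e inequality $\operatorname{Var}_\nu(\varphi)\leq\frac1{2\gamma}\int\norm{\D\varphi}^2d\nu$ holds on $\FC$ if, and only if, $\operatorname{Var}_\nu(P(t)f)\leq e^{-2\gamma t}\operatorname{Var}_\nu(f)$ for all $f\in L^2(\X,\nu)$ and $t>0$.
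\item The logarithmic Sobolev inequality $\operatorname{Ent}_\nu(\varphi^2)\leq\frac1\gamma\int\norm{\D\varphi}^2d\nu$ holds on $\FC$ if, and only if, $P(t)$ is a contraction from $L^q(\X,\nu)$ to $L^r(\X,\nu)$ whenever $1<q\leq r\leq1+(q-1)e^{2\gamma t}$.
\item The measure $\nu$ is ergodic for $P(t)$ if, and only if, every $u\in W^{1,2}(\X,\nu)$ with $\D u=0$ is constant.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{main} and Fatou's lemma, each of the two inequalities holds on $\FC$ exactly when it holds on $\Dom(\EE)$. Then (i) follows from the spectral theorem, and (ii) from Gross's equivalence between the logarithmic Sobolev inequality and hypercontractivity \cite{Gro75}. For (iii), the functions fixed by the semigroup are the $u\in\Dom(\EE)$ with $\EE(u)=0$.
\end{proof}

\section{Examples}\label{ex}

\subsection{The two diffusions on the torus}

In \cite{ZZ18} the form $\bar\EE$ is defined as the closure of the gradient form on a class of cylindrical functions that contains $\FC$. By \cite[Theorems 1.1--1.3]{ZZ18}, it is a restriction of $\EE$ and it is associated with a diffusion. Thus
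\[
W^{1,2}(\X,\nu)\subseteq\Dom(\bar\EE)\subseteq\Dom(\EE),
\]
and Theorem \ref{main} gives $\bar\EE=\EE$. So this diffusion and the solution of \eqref{eq} have the same semigroup in $L^2(\X,\nu)$. Both have continuous paths, hence they have the same law for $\nu$-almost every starting point.

\subsection{The whole space at high temperature}

In the high temperature regime of \cite{DHYZ}, equation \eqref{eq} on $\R^3$ has a unique invariant measure, which satisfies all the Osterwalder--Schrader axioms. It is the limit of the measures $\nu_\ell$, so Hypotheses \ref{hyp}(b) hold. Theorems \ref{clos} and \ref{main} show that the gradient form of this Euclidean field is closable, and that its closure generates the dynamics constructed in \cite{DHYZ}.

\subsection{Mixtures of phases}

At low temperature a limit $\nu$ of periodic measures is expected to be a mixture of several invariant measures. Our results pass to the components of any such mixture that have positive weight.

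\begin{prop}
Assume Hypotheses \ref{hyp}, and let $\nu'=g\nu$ be an invariant probability measure with $g$ bounded. Then $\nu'$ is reversible, and Theorems \ref{clos} and \ref{main} hold with $\nu'$ in place of $\nu$.
\end{prop}

\begin{proof}
Invariance of $\nu'$ and symmetry of $P(t)$ give $P(t)g=g$. Hence $\EE_t(g)=0$, that is, $g(x)=g(y)$ for $\pi_t$-a.e.\ $(x,y)$. So $\nu'$ is reversible, and its approximating forms satisfy $\EE'_t(\varphi)=\EE_t(g\varphi,\varphi)$.

By Theorem \ref{main}, $g\in W^{1,2}(\X,\nu)$ and $\D g=0$. Let $\varphi\in\FC$. Approximating $g$ by cylindrical functions, we get $g\varphi\in W^{1,2}(\X,\nu)$ and $\D(g\varphi)=g\,\D\varphi$. Therefore
\[
\EE'(\varphi)=\EE(g\varphi,\varphi)=\frac12\int_\X\norm{\D\varphi}^2d\nu',
\]
which gives Theorem \ref{clos} for $\nu'$.

If $f$ is bounded and $t>0$, then $P(t)f$ is a limit of cylindrical functions in $W^{1,2}(\X,\nu)$. Since $g$ is bounded, the convergence also holds in $W^{1,2}(\X,\nu')$. Functions of the form $P(t)f$ are dense in $\Dom(\EE')$, and Theorem \ref{main} for $\nu'$ follows.
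\end{proof}

\appendix

\section{Proof of Proposition \ref{two}}\label{app}

\noindent\textbf{\emph{Step 1.}} We first prove the statements on the lattice. Equation \eqref{sde} is a non-explosive gradient diffusion in the Euclidean space $(\R^{\Lambda_n},\scal\cdot\cdot_n)$. Its invariant measure $\nu^n$ has a smooth positive density and is reversible. Its semigroup $P^n(t)$ has Dirichlet form $\EE^n(u,v)=\frac12\int\scal{\nabla u}{\nabla v}_n\,d\nu^n$. For $u,v\in C_b^\infty(\R^{\Lambda_n})$,
\begin{equation}\label{A1}
\E\big[(u(X^n(t))-u(X^n(0)))\,(v(X^n(t))-v(X^n(0)))\big]=2\int_0^t\EE^n(P^n(s)u,v)\,ds .
\end{equation}
If $u=v$, the spectral theorem bounds the right hand side by $2t\,\EE^n(u,u)$. This is the lattice version of \eqref{upper}.

The drift of \eqref{sde} at each site is non-decreasing in the values at the other sites. So the flow preserves the coordinatewise order, and $P^n(s)$ maps increasing functions to increasing functions. If $u$ and $v$ are increasing, all the partial derivatives of $P^n(s)u$ and of $v$ are non-negative. Then \eqref{A1} is non-negative, which is the lattice version of \eqref{pos}.

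For \eqref{fourth} we use the forward-backward decomposition of Lyons and Zheng \cite{LZ88}. Let $I$ be the integral over $[0,t]$ of the drift of \eqref{sde} tested against $h$, and let $\Gamma:=\scal{X^n(t)-X^n(0)}{h}_n$. Then $\Gamma-I$ is a centered Gaussian variable with variance $t\scal hh_n$. Time reversal on $[0,t]$ preserves the law of $X^n$, fixes $I$ and changes the sign of $\Gamma$. Hence $\Gamma+I$ has the same Gaussian law. By convexity,
\[
\E[\Gamma^4]\leq\tfrac12\E[(\Gamma-I)^4]+\tfrac12\E[(\Gamma+I)^4]=3t^2\scal hh_n^2 .
\]

\noindent\textbf{\emph{Step 2.}} Let $\Lambda=\T^3_\ell$. Given $\varphi$ as in \eqref{cyl}, we apply Step 1 to $u=f(\scal\cdot{h_1}_n,\scal\cdot{h_2}_n,\dots)$. This function is increasing if $\varphi\in\mathcal C_+$, and
\[
\scal{\nabla u}{\nabla u}_n=\sum_{i,j}\partial_if\,\partial_jf\,\scal{h_i}{h_j}_n,\qquad\scal{h_i}{h_j}_n\to\scal{h_i}{h_j}.
\]
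The integrands in \eqref{upper} and \eqref{pos} are bounded continuous functions of finitely many linear functionals. So these inequalities pass to the limit by Proposition \ref{lattice}. Inequality \eqref{fourth} passes to the limit by Fatou's lemma. Symmetry is preserved as well, because $\pi_t$ is determined by its finite dimensional marginals.

\noindent\textbf{\emph{Step 3.}} Let $\Lambda=\R^3$. By the Skorokhod theorem there are random variables $x_n\sim\nu_{\ell_n}$ and $x\sim\nu$, independent of the noise, such that $x_n\to x$ almost surely in $\X_\infty$. By Proposition \ref{known}(ii), the pair $(x_n,X_{\ell_n}(t,x_n))$ converges in probability to $(x,X_\infty(t,x))$.

Testing a periodic distribution against $h\in C_c^\infty(\R^3)$ is the same as testing it on the torus against the periodization of $h$. Periodization preserves non-negativity. For $n$ large it also preserves the inner products of finitely many given test functions. Hence the statements of Step 2 pass to the limit $n\to\infty$ in the same way.\qed

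\begin{thebibliography}{99}

\bibitem{ALZ06} S. Albeverio, S. Liang, B. Zegarlinski, \emph{Remark on the integration by parts formula for the $\phi^4_3$-quantum field model}, Infin. Dimens. Anal. Quantum Probab. Relat. Top. 9 (2006), 149--154.

\bibitem{AR91} S. Albeverio, M. R\"ockner, \emph{Stochastic differential equations in infinite dimensions: solutions via Dirichlet forms}, Probab. Theory Related Fields 89 (1991), 347--386.

\bibitem{AES16} L. Ambrosio, M. Erbar, G. Savar\'e, \emph{Optimal transport, Cheeger energies and contractivity of dynamic transport distances in extended spaces}, Nonlinear Anal. 137 (2016), 77--134.

\bibitem{As26} O. J. Assaad, \emph{Small-time Wasserstein action for KPZ and $\Phi^4_3$}, arXiv:2610.38785.

\bibitem{BF} D. A. Bignamini, S. Ferrari, \emph{On generators of transition semigroups associated to semilinear stochastic partial differential equations}, arXiv preprint, October 2020.

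\bibitem{CC18} R. Catellier, K. Chouk, \emph{Paracontrolled distributions and the 3-dimensional stochastic quantization equation}, Ann. Probab. 46 (2018), 2621--2679.

\bibitem{CGW22} A. Chandra, T. S. Gunaratnam, H. Weber, \emph{Phase transitions for $\phi^4_3$}, Comm. Math. Phys. 392 (2022), 691--782; arXiv:2006.15933.

\bibitem{DD20} G. Da Prato, A. Debussche, \emph{Gradient estimates and maximal dissipativity for the Kolmogorov operator in $\Phi^4_2$}, Electron. Commun. Probab. 25 (2020).

\bibitem{DHYZ} P. Duch, M. Hairer, J. Yi, W. Zhao, \emph{Ergodicity of infinite volume $\Phi^4_3$ at high temperature}, arXiv:2508.07776.

\bibitem{Gro75} L. Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math. 97 (1975), 1061--1083.

\bibitem{GH19} M. Gubinelli, M. Hofmanov\'a, \emph{Global solutions to elliptic and parabolic $\Phi^4$ models in Euclidean space}, Comm. Math. Phys. 368 (2019), 1201--1266.

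\bibitem{GH21} M. Gubinelli, M. Hofmanov\'a, \emph{A PDE construction of the Euclidean $\Phi^4_3$ quantum field theory}, Comm. Math. Phys. 384 (2021), 1--75.

\bibitem{GIP15} M. Gubinelli, P. Imkeller, N. Perkowski, \emph{Paracontrolled distributions and singular PDEs}, Forum Math. Pi 3 (2015), e6.

\bibitem{Hai14} M. Hairer, \emph{A theory of regularity structures}, Invent. Math. 198 (2014), 269--504.

\bibitem{HL15} M. Hairer, C. Labb\'e, \emph{A simple construction of the continuum parabolic Anderson model on $\R^2$}, Electron. Commun. Probab. 20 (2015).

\bibitem{HM18} M. Hairer, K. Matetski, \emph{Discretisations of rough stochastic PDEs}, Ann. Probab. 46 (2018), 1651--1709.

\bibitem{HP91} I. Herbst, L. Pitt, \emph{Diffusion equation techniques in stochastic monotonicity and positive correlations}, Probab. Theory Related Fields 87 (1991), 275--312.

\bibitem{JP} A. Jagannath, N. Perkowski, \emph{A simple construction of the dynamical $\Phi^4_3$ model}, arXiv:2108.13335.

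\bibitem{LZ88} T. J. Lyons, W. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988), 249--271.

\bibitem{MoW20} A. Moinat, H. Weber, \emph{Space-time localisation for the dynamic $\Phi^4_3$ model}, Comm. Pure Appl. Math. 73 (2020), 2519--2555.

\bibitem{MW17} J.-C. Mourrat, H. Weber, \emph{The dynamic $\Phi^4_3$ model comes down from infinity}, Comm. Math. Phys. 356 (2017), 673--753.

\bibitem{MWX17} J.-C. Mourrat, H. Weber, W. Xu, \emph{Construction of $\Phi^4_3$ diagrams for pedestrians}, in: From Particle Systems to Partial Differential Equations, Springer Proc. Math. Stat. 209 (2017), 1--46.

\bibitem{Nag26} H. Nagoji, \emph{Maximal dissipativity for the Dirichlet operator associated to the dynamical $\Phi^4$ model on the plane}, arXiv:2611.19677.

\bibitem{RZZ17} M. R\"ockner, R. Zhu, X. Zhu, \emph{Restricted Markov uniqueness for the stochastic quantization of $P(\Phi)_2$ and its applications}, J. Funct. Anal. 272 (2017), 4263--4303.

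\bibitem{ZZ18} R. Zhu, X. Zhu, \emph{Dirichlet form associated with the $\Phi^4_3$ model}, Electron. J. Probab. 23 (2018); arXiv:1703.09987.

\bibitem{ZZlat} R. Zhu, X. Zhu, \emph{Lattice approximation to the dynamical $\Phi^4_3$ model}, Ann. Probab. 46 (2018), 397--455.

\end{thebibliography}

\end{document}
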